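\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ceils}[1]{\left\lceil #1 \right\rceil}
\newcommand{\floors}[1]{\left\lfloor #1 \right\rfloor}

\begin{document}

\title{Space-Time Lower Bounds for Linear Degeneracy Testing\\ with Applications to $k$-SUM and Convex Hulls}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study decision problems on a machine that has $N$ numbers in read-only memory and $S \geq \lg N$ bits of workspace. In one step the machine may evaluate any semialgebraic predicate on a bounded number of inputs. It may be randomized and nonuniform. We prove that, when $S$ is small, such a machine cannot substantially improve on exhaustive search. For every family $H$ of integer linear forms of bounded $\ell_1$-norm, deciding whether some form of $H$ vanishes at the input takes time at least $|H|/(S\,2^{\sqrt{\lg N}})^{O(1)}$. In particular, with $N^{o(1)}$ bits of workspace, $k$-SUM takes $N^{k-o(1)}$ time for every fixed $k$, although $O(N \lg^2 N)$ predicates suffice when space is unlimited. In the same setting, detecting three collinear points or a negative triangle takes $N^{3-o(1)}$ time, and detecting a degenerate facet of a convex hull in odd dimension $d$ takes $N^{\ceils{d/2}-o(1)}$ time. All these exponents are optimal.
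\end{abstract}

\section{Introduction}

\subsection{Problem Area}
Suppose that $N$ numbers lie in a read-only array, and that an algorithm has only $S$ bits in which to remember what it has learned about them. For some problems with long outputs, the price of this restriction is known exactly. When $\lg N \leq S \leq N/\lg N$, sorting takes $\Theta(N^2/S)$ time \cite{Bea91,PR98}. Darwish, Elmasry, and Katajainen \cite{DEK15} reached the same optimal bound for planar convex hulls, and trade-off algorithms are now known for many other geometric problems \cite{BKM18}. The lower bounds in this area mostly charge each stretch of a computation for the output that it produces, so they do not apply when the answer is a single bit.

The classical exception is element distinctness. Improving on Borodin et al.~\cite{BFMUW87}, Yao \cite{Yao94} proved that a comparison-based algorithm for this problem has space-time product at least $N^{2-O(1/\sqrt{\lg N})}$.

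Element distinctness is the simplest case of \emph{linear degeneracy testing}, where we ask whether some member of a given family of linear forms vanishes at the input. The best-known case is $k$-SUM: do some $k$ of the $N$ numbers add up to zero? It underlies the detection of collinear points, degenerate facets, and many other configurations \cite{Eri99b,GO95}. Trying all $k$-tuples takes $O(N^k)$ time and $O(\lg N)$ bits. Polynomially faster methods for real inputs are known, but they use polynomial workspace, and Lincoln et al.~\cite{LVWW16} asked how well time can be traded for space. Decision-tree lower bounds cannot explain the need for memory. Kane, Lovett, and Moran \cite{KLM19} showed that $O(N\lg^2 N)$ linear tests, each on $2k$ numbers, are enough to solve $k$-SUM.

\subsection{Model of Computation}
\label{sec:model}
The input is $x=(x_1,\ldots,x_N)\in\R^N$. A \emph{test of arity $s$} consists of a set $Q$ of at most $s$ positions and a finite list of real polynomials in the variables $x_a$, $a\in Q$. Its outcome is the list of their signs. There is no restriction on the degrees, the coefficients, or the length of the list.

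A \emph{program of arity $s$} is a finite directed acyclic graph with a start node. Every node other than a sink carries a test of arity $s$ and has one outgoing edge for each outcome. Every sink accepts or rejects. The program uses \emph{space} $S$ if it has at most $2^S$ nodes, and \emph{time} $T$ if it makes at most $T$ tests on every input. We take $S$ and $T$ to be positive integers with $S\geq\lg N$, where $\lg$ is the binary logarithm. A \emph{randomized program} is a probability distribution on finitely many programs that obey these bounds. It must answer each input correctly with probability at least $2/3$. Random bits are thus free and may be reread.

A polynomial-time RAM algorithm with $O(S)$ bits of workspace becomes a program of space $O(S)$, provided that it examines the input only through tests of bounded arity. A node records the step number and the contents of the workspace. Comparisons, orientation tests, and in-circle tests are all allowed. So are comparisons between quantities that are computed from $O(1)$ inputs by arithmetic and roots; such a quantity is stored by storing the positions on which it depends. The model does not allow rounding or hashing of input numbers, or sums of unboundedly many of them.

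\subsection{Our Results}
Fix $s\geq2$. A \emph{short form} is a nonzero vector $f\in\Z^N$ with $\sum_a|f_a|\leq s$. It \emph{vanishes} at $x$ if $f\cdot x=0$. We call $x$ \emph{generic} if no short form vanishes at $x$. For a set $H$ of short forms, we call $x$ \emph{simply $H$-degenerate} if some $f\in H$ vanishes at $x$ and every short form that vanishes at $x$ is proportional to $f$.

\begin{theorem}
\label{thm:main}
For every $s\geq 2$ there is a constant $c$ such that the following holds for all sufficiently large $N$ and every nonempty set $H$ of short forms. If a randomized program of arity $s$, space $S$, and time $T$ accepts the simply $H$-degenerate integer inputs and rejects the generic integer inputs, then
\[
T\;\geq\;\frac{|H|}{\bigl(S\,2^{\sqrt{\lg N}}\bigr)^{c}}\,.
\]
\end{theorem}

Testing the forms one at a time takes $|H|$ steps and $O(\lg N)$ bits. Hence, for $S=N^{o(1)}$, the theorem determines the complexity of every such family up to a factor of $N^{o(1)}$. Saving a factor of $N^{\varepsilon}$ over exhaustive search requires $N^{\Omega(\varepsilon)}$ bits of workspace. A polynomial dependence on $S$ is unavoidable: for example, $3$-SUM can be solved in $O(N^{3-2\alpha})$ time with $O(N^\alpha)$ words for $\alpha\leq1/2$ \cite{LVWW16}. We do not determine the best value of $c$. For element distinctness with comparisons, Yao's bound has the better dependence on $S$.

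In the first part of the paper (Sections~\ref{sec:digits} and~\ref{sec:runs}), we encode random digit strings as numbers and bound the rate at which a program can find linear relations among their leading digits. In the second part (Section~\ref{sec:planting}), we deduce Theorem~\ref{thm:main} by planting one exact relation. In the third part (Section~\ref{sec:applications}), we derive the bounds of Table~\ref{table:bounds}.

\begin{table}[tb]
\caption{Time bounds for fixed $k$ and $d$. The earlier lower bounds hold for any workspace, but only for the tests named. The new ones hold for $S=N^{o(1)}$ and all tests of bounded arity. The upper bounds use $O(\lg N)$ bits.}
\label{table:bounds}
\begin{center}
\small
\begin{tabular}{|l|l|c|c|}
\hline
\textbf{Problem} & \textbf{Earlier lower bound} & \textbf{This paper} & \textbf{Upper bound}\\
\hline
$k$-SUM & $\Omega(N^{\ceils{k/2}})$, $k$-term linear \cite{Eri99a} & $N^{k-o(1)}$ & $O(N^k)$\\
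negative triangle, $N$ vertices & $\Omega(N^2)$, input size & $N^{3-o(1)}$ & $O(N^3)$\\
$d+1$ points on a hyperplane & $\Omega(N^{d})$, orientation \cite{Eri99b} & $N^{d+1-o(1)}$ & $O(N^{d+1})$\\
four points on a circle & $\Omega(N^{3})$, in-circle \cite{Eri99b} & $N^{4-o(1)}$ & $O(N^4)$\\
degenerate facet, odd $d$ & $\Omega(N^{\ceils{d/2}-1})$, orientation \cite{Eri99b} & $N^{\ceils{d/2}-o(1)}$ & $O(N^{\ceils{d/2}})$\\
\hline
\end{tabular}
\end{center}
\end{table}

\subsection{Related Models}
In a \emph{decision tree}, space is free. Erickson's bound for $k$-SUM \cite{Eri99a} allows linear tests on only $k$ numbers. Ailon and Chazelle \cite{AC05} obtained weaker bounds for somewhat larger arity, and at arity $2k$ the complexity is nearly linear \cite{KLM19}. In Theorem~\ref{thm:main} the arity affects only the constant $c$. We know of no earlier superquadratic bound for $k$-SUM that allows tests of arity $2k$, under any restriction on space.

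In a \emph{multi-way branching program}, a step reads a whole input value, so hashing is possible. Element distinctness then takes only about $N^{3/2}$ randomized time in polylogarithmic space \cite{BCM13,LZ23}, and random instances of $k$-SUM take about $N^{k-1/2}$ \cite{BGNV18}. Some restriction on the tests is therefore necessary for a statement like Theorem~\ref{thm:main}. The known lower bounds for explicit decision problems in that model are only slightly superlinear \cite{BSSV03}, and we do not improve them.

\section{Digit Matrices}
\label{sec:digits}

\subsection{Assumptions}
Until the end of Section~\ref{sec:planting}, we fix $s$ and a randomized program of arity $s$ and space $S$. We assume that $N$ is large in terms of $s$. Hidden constants depend only on $s$. Define
\[
\mu=s^2+s+1,\qquad y_r=3^{s-r}\mu,\qquad \sigma_r=y_1-y_r\qquad(1\leq r\leq s).
\]
These constants satisfy
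\begin{equation}
\label{eq:sigma}
\sigma_1=0,\qquad \sigma_r=\sigma_{r-1}+2y_r\quad(r\geq2),\qquad \sigma_s-\sigma_r=y_r-\mu .
\end{equation}
Let $A=\ceils{s^2\lg(3s)}$, let $L$ be the least odd integer that is at least $S\,2^{A\sqrt{\lg N}}$, and put
\[
m=\ceils{s\log_L N}+\sigma_s+s^2+4,\qquad z=CS,
\]
where the constant $C\geq1$ is chosen in Section~\ref{sec:inequalities}. Then $m\lg L=O(S)$. Also $m\leq (s/A)\sqrt{\lg N}+O(1)$, so $2^m\leq(3s)^{sm}=O(2^{\sqrt{\lg N}})$. Since $A\geq2$, for large $N$ we have
\begin{equation}
\label{eq:L}
(3s)^{sm}\leq L\qquad\text{and}\qquad 7sz\,2^{m+1}\leq L .
\end{equation}

\subsection{Encoding Digits as Numbers}
A \emph{digit} is one of the $L$ integers of absolute value at most $h=(L-1)/2$. A \emph{digit matrix} $X$ has $N$ rows $X_1,\ldots,X_N$ and $m$ columns. The \emph{$i$-prefix} of a row consists of its first $i$ digits, for $0\leq i\leq m$.

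We turn each row into a number in which every digit outweighs all later ones. Separated scales of this kind are a familiar device \cite{EM90,Eri99a}. Let $\mathcal P$ be the finite set consisting of the short forms and all polynomials tested by the randomized program. Let $D$ bound their total degrees. Give the variable $\varepsilon_j$ the weight $\omega_j=(D+1)^{m-j}$, for $1\leq j\leq m$, and give a monomial the sum of the weights of its factors. Distinct monomials of degree at most $D$ have distinct weights. The input encoded by $X$ is
\[
x_a(X)=\sum_{j=1}^m X_{aj}\,B^{\omega_j}\qquad(1\leq a\leq N),
\]
where $B$ is a large integer.

For $P\in\mathcal P$, let $P_X(\varepsilon_1,\ldots,\varepsilon_m)$ be the polynomial obtained by substituting $\sum_j X_{aj}\varepsilon_j$ for each $x_a$. There are finitely many pairs $(P,X)$. We can therefore fix $B$ so that $P(x(X))$ always has the sign of the coefficient of the heaviest monomial of $P_X$, unless $P_X$ is the zero polynomial. In particular, a short form vanishes at $x(X)$ exactly when it vanishes on every column of $X$. From now on we speak of running a program on $X$.

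\subsection{What a Test Can See}
Consider a test on a set $Q$. A position $a\in Q$ is \emph{$i$-tied} in this test if some linear dependency among the $i$-prefixes of the rows in $Q$ has a nonzero coefficient at $a$. All positions of $Q$ are $0$-tied, and a $j$-tied position is $i$-tied for every $i\leq j$.

Suppose that $X$ and $X'$ agree in their first $i$ columns and in all rows that are $i$-tied in the test. Let $c_j,c'_j\in\R^Q$ be their $j$th columns restricted to $Q$, and let $V$ be the span of $c_1,\ldots,c_i$. The dependencies among the $i$-prefixes are the vectors orthogonal to $V$. If $a$ is not $i$-tied, they all vanish at $a$, so the unit vector at $a$ lies in $V$. Hence $c'_j-c_j\in V$ for all $j>i$.

It follows that, for each polynomial $P$ of the test, $P_{X'}$ arises from $P_X$ by adding to each $\varepsilon_u$ with $u\leq i$ a linear combination of $\varepsilon_{i+1},\ldots,\varepsilon_m$. This substitution turns a monomial into itself plus lighter monomials. It preserves the heaviest term, and it preserves the zero polynomial. Thus $P$ has the same sign on both inputs, which proves the following lemma.

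\begin{lemma}
\label{lem:local}
The outcome of a test is determined by the first $i$ columns of $X$ together with the rows that are $i$-tied in the test.
\end{lemma}

We also need to know that dependencies have small coefficients. A \emph{pattern} is a sequence $\lambda=(\lambda_1,\ldots,\lambda_r)$ of nonzero integers with $1\leq r\leq s$ and $|\lambda_u|\leq(sL)^s$. There are at most $s\,(2(sL)^s)^s\leq L^{s^2+1}$ patterns in all.

An $i$-tied position belongs to a minimal set of positions whose $i$-prefixes are dependent. If that set has $r$ members, Cramer's rule expresses the dependency by minors of order $r-1$. Their absolute values are at most $(r-1)!\,h^{r-1}$, and by minimality none is zero. We record this as follows.

\begin{lemma}
\label{lem:circuit}
If $a$ is $i$-tied in a test, then there are distinct positions $a_1=a,a_2,\ldots,a_r$, all $i$-tied in that test, and a pattern $\lambda$ such that the $i$-prefix of $\sum_u\lambda_uX_{a_u}$ is zero.
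\end{lemma}

\section{Counting Relations}
\label{sec:runs}

\subsection{The Arguments of Borodin et al.\ and Yao}
The standard method \cite{BFKLT81,BFMUW87} cuts a computation into short pieces. A piece that starts at a fixed node is a decision tree. If such a tree is exponentially unlikely to make much progress on a random input, a union bound covers all $2^S$ starting nodes. Yao \cite{Yao94} refined the method by using a hierarchy of time scales. We borrow both ideas.

For element distinctness, progress means comparing two close numbers, and a short piece touches few close pairs. With longer forms this sparsity is lost. The $t$ numbers touched by a piece have about $t^r$ sums of $r$ terms, many of which nearly vanish, and the program might steer towards them. We therefore count \emph{all} relations among the rows that have been tied, whether or not they have been tested. Few such relations imply few tied rows, by Lemma~\ref{lem:circuit}. The main work is to prove a converse that is strong enough to close an induction.

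\subsection{Runs and Tuples}
In this section we fix one deterministic program from the distribution, and $X$ is a uniformly random digit matrix. A \emph{run} $W$ is specified by a node and a length $|W|\in\{1,\ldots,2^S\}$. On input $X$, it consists of the tests met by following the program from that node for $|W|$ steps, or until a sink is reached. There are at most $4^S$ runs. For a given $X$, we may cut a run into consecutive pieces, each of which is again a run.

Let $R_i(W)$ be the set of positions that are $i$-tied in at least one test of $W$. Then $R_j(W)\subseteq R_i(W)$ for $i\leq j$, and $|R_0(W)|\leq s|W|$.

A \emph{tuple} $(a_1,\ldots,a_r)$ always consists of distinct positions. Given a pattern $\lambda$ of length $r$ and a \emph{target} $v\in\Z^m$, the tuple \emph{hits $v$ to depth $j$} if $\sum_u\lambda_uX_{a_u}$ and $v$ have the same $j$-prefix. For $0\leq i\leq j\leq m$, define
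\[
M_r(W;i,j)=\max_{\lambda,v}\ \#\{\text{$r$-tuples in $R_i(W)$ that hit $v$ to depth $j$}\},
\]
and write $M_r(W,j)=M_r(W;j,j)$. We use two immediate properties.
\begin{description}
\item[Monotonicity:] $M_r(W;i,j)$ does not increase when $i$ or $j$ increases.
\item[Fixing an entry:] For $r\geq2$, at most $M_{r-1}(W,i)$ of the tuples in $R_i(W)$ that hit $v$ to depth $i$ have a prescribed position $b$ in a prescribed place $u$. Indeed, their other entries hit $v-\lambda_uX_b$.
\end{description}

\subsection{Opening Rows}
Fix $i\leq j$, a pattern $\lambda$ of length $r$, and a target $v$. An \emph{inspection} is a deterministic procedure that is given the first $i$ columns of $X$ and then \emph{opens} distinct rows one at a time, reading their remaining digits. Before each opening it writes a list of $r$-tuples, possibly empty. Every listed tuple must consist of the row about to be opened and rows opened earlier.

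Let $n_q$ be the length of the $q$th list, and let $Y_q$ be the number of its tuples that hit $v$ to depth $j$. Put $p=L^{i-j}$. Given everything read so far, the unread digits of the next row are independent and uniform. That row has a nonzero coefficient in every listed tuple, and the other rows of the tuple are known. Each listed tuple therefore hits with probability at most $p$. So the conditional expectation of $Y_q$ is at most $pn_q$.

For a tail bound, fix $\Delta\geq1$ and replace every list longer than $\Delta$ by the empty list. Now $0\leq Y_q\leq\Delta$. Since $e^t\leq1+2t$ on $[0,1]$, the conditional expectation of $\exp(Y_q/\Delta)$ is at most $\exp(2pn_q/\Delta)$. Consequently $\exp(\sum_q(Y_q-2pn_q)/\Delta)$ has expectation at most $1$. Markov's inequality gives the second part of the next lemma.

\begin{lemma}
\label{lem:open}
Every inspection satisfies $\E\sum_qY_q\leq L^{i-j}\,\E\sum_qn_q$. Moreover, for each $\Delta\geq1$, with probability at least $1-e^{-z}$, either some list is longer than $\Delta$ or
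\begin{equation}
\label{eq:tail}
\sum_qY_q\leq2L^{i-j}\sum_qn_q+z\Delta .
\end{equation}
\end{lemma}

\subsection{Single and Double Replays}
\label{sec:inequalities}
An inspection can simulate any run $W$. At each test it determines the $i$-tied positions from the first $i$ columns, and it opens those that are not yet open, in increasing order. By Lemma~\ref{lem:local}, it then knows the outcome. The simulation needs exactly the rows in $R_i(W)$. It also reveals $R_j(W)$, because a dependency among $j$-prefixes involves only $i$-tied rows. We use two inspections of this kind.

\begin{description}
\item[Single replay of $W$:] Simulate $W$. Before opening a row $b$, list all tuples that consist of $b$ and earlier opened rows and that hit $v$ to depth $i$.
\item[Double replay of $w$ and $W$:] First simulate $w$, listing nothing. Then simulate $W$ from its beginning. Before opening a new row $b$ in this second phase, list all tuples that consist of $b$ and earlier opened rows, hit $v$ to depth $i$, and have $a_1\in R_j(w)$.
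\end{description}

Call $X$ \emph{typical} if the alternative in Lemma~\ref{lem:open} holds for both inspections, for all runs $w$ and $W$, all $i\leq j$, all patterns and targets, and all integers $1\leq\Delta\leq N^s$. Only targets with entries of absolute value at most $s(sL)^sh$ matter, and there are at most $L^{(s+2)m}$ of them. The logarithm of the total number of choices is thus $O(S+m\lg L)=O(S)$. We fix $C$ so large that $X$ is typical with probability at least $1-N^{-s}$.

Let $X$ be typical. The single replay lists each tuple in $R_i(W)$ that hits $v$ to depth $i$ exactly once. For $r=1$ and $i=0$, its lists have length at most $1$ and total length at most $s|W|$. For $r\geq2$, their total length is at most $M_r(W,i)$, and fixing an entry shows that each has length at most
\[
\Delta=rM_{r-1}(W,i)\leq N^s .
\]
(If this number is zero, there is nothing to count.) Substituting these bounds in \eqref{eq:tail} gives parts (a) and (b) of Lemma~\ref{lem:three} below.

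Next let $r\geq2$, cut $W$ into pieces, and consider a tuple in $R_j(W)$ that hits $v$ to depth $j$. Assign it to a piece $w$ with $a_1\in R_j(w)$. At most $M_r(w;i,j)$ of the tuples assigned to $w$ lie entirely in $R_i(w)$.

Every other tuple assigned to $w$ is listed in the double replay of $w$ and $W$, since the last of its rows to be opened is opened in the second phase. As $w$ is a piece of $W$, all rows opened in this replay lie in $R_i(W)$. Hence no list is longer than $\Delta$. Fixing the first entry shows that the lists have total length at most $|R_j(w)|\,M_{r-1}(W,i)$. Now \eqref{eq:tail} gives part (c). The pieces depend on $X$, but this is harmless because typicality covers all pairs of runs.

\begin{lemma}
\label{lem:three}
Let $X$ be typical, let $W$ be a run, and let $0\leq i\leq j\leq m$ and $2\leq r\leq s$. Then:
\begin{enumerate}
\item[(a)] $M_1(W;0,j)\leq2s|W|L^{-j}+z$.
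\item[(b)] $M_r(W;i,j)\leq2L^{i-j}M_r(W,i)+sz\,M_{r-1}(W,i)$.
\item[(c)] For every way of cutting $W$ into pieces $w$,
\[
M_r(W,j)\leq\sum_w\Bigl(M_r(w;i,j)+\bigl(2L^{i-j}|R_j(w)|+sz\bigr)M_{r-1}(W,i)\Bigr).
\]
\end{enumerate}
\end{lemma}

The gain in (c) comes from the order of the double replay. By simulating the short piece first, we confine $a_1$ to the small set $R_j(w)$ while another row of the tuple is still unread beyond depth $i$.

\subsection{Analysis}
Fix a typical $X$. We prove the following statements by induction on $j=0,1,\ldots,m$. Each is asserted for all $1\leq r\leq s$ and all runs $W$ with $|W|\leq L^{j-\sigma_r}$.
\begin{enumerate}
\item[$(\mathrm{I}_j)$] If $r\geq2$, then $M_r(W;j-y_r,j)\leq(2^{j+1}-1)\cdot7sz\,L^{r-1}$.
\item[$(\mathrm{II}_j)$] $M_r(W,j)\leq L^r$.
\item[$(\mathrm{III}_j)$] $|R_j(W)|\leq L^{y_r}$.
\end{enumerate}
Since $|W|\geq1$, such runs exist only if $j\geq\sigma_r$. For $r\geq2$ this implies $j\geq2y_r$, so all depths below are nonnegative. Assume the three statements for all depths smaller than $j$.

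\paragraph{Proof of $(\mathrm{I}_j)$.}
Put $g=y_r$ and $K=L^{r-1}$. By \eqref{eq:sigma}, we have $|W|\leq L^{(j-2g)-\sigma_{r-1}}$. Statement $(\mathrm{II}_{j-2g})$ and monotonicity give
\begin{equation}
\label{eq:K}
M_{r-1}(W,j-g)\leq M_{r-1}(W,j-2g)\leq K .
\end{equation}
Lemma~\ref{lem:three}(b) then yields
\begin{equation}
\label{eq:strip}
M_r(W;j-g,j)\leq2L^{-g}M_r(W,j-g)+szK .
\end{equation}

If $j-g<\sigma_r$, then $|W|<L^g$, so $|R_{j-g}(W)|\leq sL^g$. Fixing the first entry gives $M_r(W,j-g)\leq sL^gK$. The right side of \eqref{eq:strip} is then at most $(2s+sz)K\leq7szK$, as required.

Otherwise, cut $W$ into at most $L^g$ pieces $w$ of length at most $L^{j-g-\sigma_r}$. By $(\mathrm{I}_{j-g})$ and $(\mathrm{III}_{j-g})$, each piece satisfies
\[
M_r(w;j-2g,j-g)\leq(2^j-1)\cdot7szK
\qquad\text{and}\qquad
|R_{j-g}(w)|\leq L^g .
\]
Apply Lemma~\ref{lem:three}(c) at depths $j-2g$ and $j-g$, and use \eqref{eq:K}. This gives
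\[
M_r(W,j-g)\leq L^g\bigl((2^j-1)\cdot7sz+2+sz\bigr)K .
\]
By \eqref{eq:strip},
\[
M_r(W;j-g,j)\leq\bigl((2^{j+1}-2)\cdot7sz+4+3sz\bigr)K\leq(2^{j+1}-1)\cdot7szK .
\]

\paragraph{Proof of $(\mathrm{II}_j)$.}
For $r=1$, Lemma~\ref{lem:three}(a) and \eqref{eq:L} give $M_1(W,j)\leq M_1(W;0,j)\leq2s+z\leq L$. For $r\geq2$, monotonicity, $(\mathrm{I}_j)$, and \eqref{eq:L} give $M_r(W,j)\leq7sz\,2^{m+1}L^{r-1}\leq L^r$.

\paragraph{Proof of $(\mathrm{III}_j)$.}
If $j<\sigma_s$, then $|R_j(W)|\leq s|W|\leq sL^{\sigma_s-\sigma_r}\leq L^{y_r}$ by \eqref{eq:sigma}. Otherwise, cut $W$ into at most $L^{\sigma_s-\sigma_r}=L^{y_r-\mu}$ pieces $w$ of length at most $L^{j-\sigma_s}$. Statement $(\mathrm{II}_j)$ applies to each piece for every tuple length, because $\sigma_s$ is the largest of the $\sigma$'s. By Lemma~\ref{lem:circuit}, every position in $R_j(w)$ is the first entry of a tuple in $R_j(w)$ that hits $0$ to depth $j$ for some pattern. There are at most $L^{s^2+1}$ patterns, and each accounts for at most $L^s$ tuples. So $|R_j(w)|\leq L^\mu$, and summing over the pieces proves the claim.

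\medskip
This completes the induction. We need only $(\mathrm{II}_j)$, in expectation. An atypical matrix has probability at most $N^{-s}$, and $M_r(W,j)\leq N^s$ always holds. The outcome of this section is therefore the following.

\begin{lemma}
\label{lem:rate}
For $j\leq m$, $1\leq r\leq s$, and every run $W$ with $|W|\leq L^{j-\sigma_s}$, we have $\E M_r(W,j)\leq2L^s$.
\end{lemma}

\section{Linear Degeneracy Testing}
\label{sec:planting}

\subsection{Planting a Solution}
We now prove Theorem~\ref{thm:main}. Write each form of $H$ as a pattern together with the increasing tuple of its nonzero positions. At most $(2s+1)^s\leq L$ patterns occur. Hence some pattern $\lambda$, of length $r$, is shared by a set $\mathcal A$ of at least $|H|/L$ tuples. For $\mathbf a\in\mathcal A$, let $f_{\mathbf a}$ be the corresponding form, and let $Z_{\mathbf a}$ be the event that it vanishes on every column of $X$.

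A single uniform column satisfies the equation with probability at least $(3s)^{-s}/L$. To see this, take any integers $t_1,\ldots,t_{r-1}$ of absolute value at most $h/s$. There are at least $h/s\geq L/(3s)$ choices for each. The numbers
\[
\lambda_rt_1,\ \ldots,\ \lambda_rt_{r-1},\ -\sum_{u<r}\lambda_ut_u
\]
are digits and solve the equation, and different choices give different solutions. By \eqref{eq:L},
\begin{equation}
\label{eq:planted}
\Pr[Z_{\mathbf a}]\geq L^{-m-1}.
\end{equation}

The \emph{planted distribution} chooses $\mathbf a$ uniformly from $\mathcal A$, and then chooses $X$ uniformly subject to $Z_{\mathbf a}$. The \emph{twin} $X'$ of $X$ is obtained by changing the last digit of row $a_1$ to a different digit, by any fixed rule.

Call $(\mathbf a,X)$ \emph{clean} if the only integer vectors that are given by a pattern and a tuple, and that vanish on the first $m-1$ columns of $X$, are proportional to $f_{\mathbf a}$. Every short form is given by a pattern and a tuple. So for a clean pair, $x(X)$ is simply $H$-degenerate and $x(X')$ is generic.

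Consider a vector $f'$ that is not proportional to $f_{\mathbf a}$. Both vectors vanish on a uniform column with probability at most $L^{-2}$, since the two equations determine some two digits from the others. Given $\mathbf a$, the columns of the planted matrix are independent, and $f'$ vanishes on each with probability at most $(3s)^s/L$. By \eqref{eq:L}, it vanishes on the first $m-1$ columns with probability at most $L^{2-m}$. There are at most $L^{s^2+1}N^s$ choices of $f'$. By the choice of $m$, the pair is clean with probability at least $1-1/L$.

\subsection{Analysis}
Suppose for a contradiction that
\begin{equation}
\label{eq:T}
T\leq|H|/L^{\sigma_s+s+4}.
\end{equation}
Since $|H|\leq(2N+1)^s$, this implies $T\leq N^s$. We may also assume that $T\leq2^S$, because programs are acyclic. Put $j=\sigma_s+\ceils{\log_LT}$. Then
\[
j\leq m-1,\qquad T\leq L^{j-\sigma_s},\qquad L^j\leq TL^{\sigma_s+1}.
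\]

Fix a deterministic program from the distribution. Let $W$ be its run of length $T$ from the start node, which is the whole computation. For uniform $X$, apply the first part of Lemma~\ref{lem:open} to the single replay of $W$, with depths $j$ and $m$, pattern $\lambda$, and target $0$. Together with Lemma~\ref{lem:rate}, this gives
\[
\sum_{\mathbf a\in\mathcal A}\Pr\bigl[\mathbf a\text{ lies in }R_j(W)\text{ and }Z_{\mathbf a}\bigr]
\leq L^{j-m}\,\E M_r(W,j)\leq2L^{s+j-m}.
\]
By \eqref{eq:planted} and \eqref{eq:T}, the probability under the planted distribution that $\mathbf a$ lies in $R_j(W)$ is at most
\[
\frac{2L^{s+j-m}}{|\mathcal A|\,L^{-m-1}}\leq\frac{2L^{s+j+2}}{|H|}\leq\frac{2TL^{\sigma_s+s+3}}{|H|}\leq\frac2L .
\]

Suppose that $(\mathbf a,X)$ is clean and that $\mathbf a$ does not lie in $R_j(W)$. No test of $W$ contains all positions of $\mathbf a$, since they would all be $j$-tied in it. By cleanness and Lemma~\ref{lem:circuit}, no position is then $(m-1)$-tied in any test of $W$. By Lemma~\ref{lem:local} with $i=m-1$, the program follows the same path on $X$ and on $X'$.

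The planted distribution does not depend on which deterministic program was fixed. Averaging over the programs, we find a clean pair for which the randomized program answers $X$ and $X'$ differently with probability at most $(2/L)/(1-1/L)\leq3/L$. But it must accept $X$ with probability at least $2/3$, and $X'$ with probability at most $1/3$. This is a contradiction, so \eqref{eq:T} is false. Since $L\leq(S\,2^{\sqrt{\lg N}})^{A+1}$, Theorem~\ref{thm:main} follows with $c=(A+1)(\sigma_s+s+4)$. \qed

\medskip
The argument works for any fixed error probability below $1/2$. It therefore also bounds expected time: stop the program after a large constant multiple of its expected time, using a counter of $O(\lg N)$ bits.

\section{$k$-SUM, Cliques, and Convex Hulls}
\label{sec:applications}

\subsection{Local Reductions}
Let $H_k$ consist of the $\binom Nk$ forms that add $k$ distinct inputs, where $2\leq k\leq s$. Theorem~\ref{thm:main} applied to $H_k$ is the lower bound for $k$-SUM. In this section, \emph{degenerate} means simply $H_k$-degenerate. Both generic and degenerate inputs consist of pairwise distinct integers.

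Each reduction below builds an instance in which every number is a polynomial in at most two of the $x_a$, a parameter $\delta>0$, and $1/\delta$. For each generic or degenerate $x$, the instance has the intended answer for all sufficiently small $\delta$.

Substitute these expressions into a test for the new problem, and expand each of its polynomials in powers of $\delta$. For small $\delta$, the sign is that of the lowest nonzero coefficient. The coefficients are polynomials in a bounded number of the $x_a$, so one test on $x$ determines the outcome. A program for the new problem thus becomes a program that separates degenerate from generic inputs, with the same nodes and the same time. We choose $s$ to be at least its arity and at least $2k$.

The geometric constructions in Section~\ref{sec:points} and the first one in Section~\ref{sec:hulls} are known \cite{Eri99b,GO95}. Expanding a square over the edges of a clique is an idea used by Abboud, Lewi, and Williams \cite{ALW14}. We give the details to show that the reductions have the required form.

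\subsection{Weighted Cliques}
Let $k\geq3$. In the complete graph on $N$ vertices, give the edge $ab$ the weight
\[
k^2\bigl(x_a^2+x_b^2+2(k-1)x_ax_b\bigr)-1 .
\]
A $k$-clique $U$ has total weight $k^2(k-1)\bigl(\sum_{a\in U}x_a\bigr)^2-\binom k2$. For integer inputs, this is negative exactly when $\sum_{a\in U}x_a=0$. The case $k=3$ is the negative-triangle problem.

\subsection{Degenerate Point Sets}
\label{sec:points}
For $d\geq2$, consider the curve $\gamma(t)=(t,t^2,\ldots,t^{d-1},t^{d+1})$ in $\R^d$. The restrictions of affine functions to $\gamma$ are the polynomials of degree at most $d+1$ that have no term in $t^d$. Hence $d+1$ distinct points of $\gamma$ lie on a hyperplane exactly when their parameters add up to zero. The points $\gamma(x_a)$ give the reduction with $k=d+1$.

Similarly, a circle meets the parabola $(t,t^2)$ in the real roots of a monic quartic with no cubic term, and every such quartic with four distinct real roots arises in this way. The points $(x_a,x_a^2)$ give the reduction to cocircularity with $k=4$.

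\subsection{Convex Hulls}
\label{sec:hulls}
Let $d=2k-1\geq3$, and take the $2N$ points $\gamma(x_a\pm\delta)$. Suppose that $x$ is generic. The sum of any $d+1=2k$ parameters is the value of a short form plus a bounded multiple of $\delta$, so it is nonzero for small $\delta$. No hyperplane then contains more than $d$ of the points, and the hull is simplicial.

Suppose instead that $x_{a_1}+\cdots+x_{a_k}=0$. The polynomial
\[
\prod_{u=1}^k\bigl((t-x_{a_u})^2-\delta^2\bigr)
\]
has degree $d+1$ and no term in $t^d$. It vanishes at $d+1$ of the parameters, and for $\delta<1/2$ it is positive at all the others. It therefore defines a supporting hyperplane through $d+1$ points. Any $d$ points of $\gamma$ are affinely independent, since their first $d-1$ coordinates lie on the moment curve. So the $d+1$ points span a facet. Each is a vertex, because $(t-t_0)^2$ is the restriction of an affine function when $d\geq3$. Thus the hull is not simplicial, and it has a \emph{degenerate facet}, one that contains more than $d$ input points.

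For comparison, reverse search \cite{AF92} with symbolic perturbation \cite{EM90} lists the $O(N^{\floors{d/2}})$ simplices of a triangulated boundary. In fixed dimension it takes $O(N)$ time per simplex and stores $O(1)$ positions. One more scan per simplex detects a degenerate facet. For odd $d$ the total time is $O(N^{\ceils{d/2}})$.

Finally, we consider extreme points in the plane. Take $k=2$ and the $2N+2$ distinct points
\[
(x_a,\,x_a^2),\qquad(-x_a,\,x_a^2+\delta),\qquad(\pm1/\delta,\,1/\delta^2).
\]
For small $\delta$, the last two are leftmost and rightmost, so they are extreme. If $x$ is generic, the other abscissae are distinct integers. The point with abscissa $t$ is then the unique minimizer of the affine function $(\xi,\eta)\mapsto\eta-2t\xi+t^2$, and all points are extreme. If $x_a+x_b=0$, then $(-x_a,x_a^2+\delta)$ lies directly above $(x_b,x_b^2)$ and below the segment joining the last two points. It is not extreme.

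In both constructions, an odd number of points is obtained by omitting one point built from $x_N$ and removing from $H_k$ the forms that involve $x_N$. The following statement collects the results of this section.

\begin{corollary}
\label{cor:applications}
Fix $k$, $d$, and the arity of the tests. Every randomized program of space $S$ for one of the following problems needs time at least $N^e/(S\,2^{\sqrt{\lg N}})^{O(1)}$, with the exponent $e$ shown.
\begin{enumerate}
\item $k$-SUM on $N$ numbers, $k\geq2$: $e=k$.
\item Detecting a negative $k$-clique in an edge-weighted graph on $N$ vertices, $k\geq3$: $e=k$.
\item Deciding whether $d+1$ of $N$ points in $\R^d$ lie on a hyperplane, $d\geq2$: $e=d+1$.
\item Deciding whether four of $N$ points in the plane lie on a circle: $e=4$.
\item Deciding whether the convex hull of $N$ points in $\R^d$ is simplicial, or whether it has a degenerate facet, for odd $d\geq3$: $e=\ceils{d/2}$.
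\item Deciding whether $N$ distinct points in the plane are all extreme: $e=2$.
\end{enumerate}
\end{corollary}

An algorithm that reports each extreme point once, in any order, can count them with $O(\lg N)$ additional bits. The last item therefore gives, in our model, a nearly quadratic small-space lower bound for the extreme-point problem posed in \cite[Section~6.4]{DEK15}, when almost all the points are extreme.

\section{Concluding Remarks}

\subsection{Summary}
The proof rests on three facts. A test sees the deep digits of a row only if the leading digits of that row take part in a linear relation. A run that ties few rows has few relations among them, as the double replay shows. A run with few relations ties few rows. The last two facts sustain each other from one depth to the next, and each step of the recursion loses only a constant factor.

The result has clear limits. The constant $c$ obtained here grows exponentially with the arity, so the bound is informative only up to a small polynomial amount of workspace. The hard integers also depend on the program, and their length is not bounded in terms of $N$ alone.

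\subsection{Related Developments}
Alman and Vassilevska Williams \cite{AV26} recently gave truly subquadratic algorithms for $3$-SUM and truly subcubic algorithms for all-pairs shortest paths; see also \cite{CIMY26}. Lower bounds that were conditional on the hardness of these problems have thereby lost their basis. Our bounds are unconditional. They show that polynomial workspace is necessary for any polynomial improvement over exhaustive search that uses tests of bounded arity. In another direction, Magniez and Zur \cite{MZ26} proved space-time lower bounds for collision finding and element distinctness under a symmetry restriction on the algorithm.

\subsection{Open Problems}
\begin{enumerate}
\item Determine the exact dependence on $S$. Combining the self-reduction of \cite{LVWW16} with the decision trees of \cite{KLM19} gives programs for $k$-SUM of arity $2k$ and time $N^k/S^{k-1}$, up to polylogarithmic factors, for $S\leq N$. Is this optimal?
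\item Decide whether $3$-SUM still needs $N^{3-o(1)}$ time in polylogarithmic space when linear tests may have arbitrary arity.
\item Decide whether a degenerate facet in even dimension $d\geq4$ can be detected in small space polynomially faster than the $O(N^{d/2+1})$ time of reverse search.
\end{enumerate}

\end{document}
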